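# Ascending HNN extensions of free groups are conjugacy separable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated subgroup of an ascending HNN extension of a free group is conjugacy separable. This extends the theorem of Dahmani, Hughes, Kudlinska and Touikan from automorphisms to all injective endomorphisms, and strengthens the residual finiteness theorem of Borisov and Sapir for these groups. It follows from a combination theorem for endomorphisms of free products.

## 1. Introduction

For an endomorphism $\phi$ of a group $\Gamma$, let
$$M(\phi)=\langle \Gamma,t\mid t\gamma t^{-1}=\phi(\gamma),\ \gamma\in\Gamma\rangle$$
be its mapping torus. Define $\chi\colon M(\phi)\to\mathbb Z$ by $\chi(\Gamma)=0$ and $\chi(t)=1$. If $\phi$ is injective, $M(\phi)$ is an ascending HNN extension. A group $G$ is *conjugacy separable* if elements that are conjugate in the profinite completion $\widehat G$ are conjugate in $G$.

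### Previous results

Suppose that $\Gamma$ is free.

- If $\phi$ is an automorphism and $M(\phi)$ is finitely generated, then $M(\phi)$ is conjugacy separable. This is the main theorem of Dahmani–Hughes–Kudlinska–Touikan [DHKT].
- If $\Gamma$ has finite rank and $\phi$ is only injective, then $M(\phi)$ is residually finite (Borisov–Sapir [BS]) and has solvable conjugacy problem (Logan [Lo]).
- For non-surjective $\phi$, conjugacy separability was known in special cases, notably for solvable Baumslag–Solitar groups and when $M(\phi)$ is hyperbolic and virtually compact special [MZ]. The latter covers hyperbolic mapping tori of irreducible endomorphisms [HaW, Ag] and, by the preprint [OA], those that are hyperbolic one-relator groups.

To my knowledge the general case was open.

### New results

**Theorem A.** *Let $\phi$ be an injective endomorphism of a free group of any rank. Every finitely generated subgroup of $M(\phi)$ is conjugacy separable.*

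This contains the main theorem of [DHKT]. It also applies to groups such as $\langle a,b,t\mid tat^{-1}=a^2,\ tbt^{-1}=b^2\rangle$, which is not virtually free-by-cyclic, not hyperbolic, and not linear [DS].

The induction needs a stronger property. We say that $s$ and $r$ *have a common power* if $s^N=r^N$ for some $N\ge1$. A group $G$ with a homomorphism $\chi\colon G\to\mathbb Z$ is **tame** if it is finitely generated, conjugacy separable, and satisfies:

> **(D)** If $\chi(s)=\chi(r)\ne0$, $\alpha\in\widehat{\mathbb Z}\smallsetminus\mathbb Z$, and $s^\alpha r^{-\alpha}\in\widehat G$ lies in $G$, then $s$ and $r$ have a common power.

Let $\Gamma=A_1*\dots*A_l*F_m$, where $F_m$ is free of finite rank $m$ and the $A_i$ are nontrivial, not necessarily finitely generated. The set $\mathcal A$ of conjugates of the $A_i$ is a *free factor system*, and its members are the *factors*. We allow $l=0$.

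A **system** is a triple $(\Gamma,\mathcal A,\phi)$ in which $\Gamma$ is torsion-free and $\phi$ is an endomorphism mapping each factor injectively into a factor. A factor $A$ is *periodic* if $a\mapsto\gamma\phi^p(a)\gamma^{-1}$ maps $A$ into itself for some $\gamma$ and some $p\ge1$. For the least such $p$, this *return map* is unique up to an inner automorphism of $A$. Its mapping torus is a **peripheral torus** of the system.

**Theorem B.** *If all peripheral tori of a system $(\Gamma,\mathcal A,\phi)$ are tame, then $M(\phi)$ is tame.*

*Proof of Theorem A from Theorem B.* By Feighn–Handel [FH, Theorem 1.2], a nontrivial finitely generated subgroup $H$ has a presentation
$$\langle t,a_1,\dots,a_m,b_1,\dots,b_k\mid ta_it^{-1}=w_i\rangle,$$
where the $w_i$ are words in the $a$'s and $b$'s. Let $B$ be free on letters $b_{i,j}$, $j\ge0$, with $b_{i,0}=b_i$. Define $\psi$ on $B*\langle a_1,\dots,a_m\rangle$ by $a_i\mapsto w_i$ and $b_{i,j}\mapsto b_{i,j+1}$. Then $H\cong M(\psi)$.

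Take as factors the conjugates of $B$, or no factors if $k=0$. The only possible peripheral torus is the free group on $t,b_1,\dots,b_k$, which is tame by Proposition 2.2(a). ∎

**Corollary C.** *Let $\phi$ be any endomorphism of a finitely generated free group $F$. Suppose that $u,v\in F$ are not twisted conjugate, that is, $v\neq xu\phi(x)^{-1}$ for all $x$. Then the same holds in some finite quotient of $F$ to which $\phi$ descends.*

*Proof.* If $ut$ and $vt$ were conjugate in $M(\phi)$, then some $\phi^a(u)$ and $\phi^b(v)$ would be twisted conjugate. Every $w$ is twisted conjugate to $\phi(w)$, so this is impossible. By Theorem B with $\mathcal A=\emptyset$, the elements $ut,vt$ are non-conjugate in a finite quotient of $M(\phi)$. Take the image of $F$ in that quotient. ∎

### Method

We reduce Theorem B to a train track map on a tree whose vertex groups may be infinitely generated (§3). Replacing the vertex groups by finite quotients gives tame quotients of $M(\phi)$ (§5). The main work is to transfer tameness back to $M(\phi)$ (§§6–7).

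Several ideas are borrowed. Vertex fillings are used in [DHKT]. Proposition 3.2 adapts Mutanguha's construction of expanding immersions [Mu]. Section 4 adapts the theory of Nielsen paths and limit trees [BH, GJLL]. The trajectories of §7 come from Goldstein–Turner [GT].

## 2. Quoted results and basic examples

Below, $F$ is a finitely generated free group.

**(K1)** Every group $F\rtimes\mathbb Z$ is conjugacy separable [DHKT].

**(K2)** A hyperbolic virtually compact special group is conjugacy separable [MZ], and products of two quasiconvex subgroups are profinitely closed in it [HW, Mi1].

**(K3)** A hyperbolic group is virtually compact special if it acts properly and cocompactly on a CAT(0) cube complex [Ag]. The same holds if it is the fundamental group of a finite graph of virtually compact special hyperbolic groups with quasiconvex edge groups [Wi].

**(K4)** For injective $\phi\colon F\to F$, the group $M(\phi)$ is hyperbolic if and only if there are no $u\ne1$ and $k,d\ge1$ with $\phi^k(u)$ conjugate to $u^d$ [Mu].

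**(K5)** Consider a $\pi_1$-injective train track map of a finite graph, with irreducible transition matrix and all edges expanding. If its mapping torus group is hyperbolic, that group acts freely and cocompactly on a CAT(0) cube complex [HaW].

**(K6)** An automorphism of a free product that is irreducible relative to a free factor system is represented by a train track map with irreducible transition matrix, on a tree for that system [FM, §8; Ly]. The terms are recalled in §3.

**(K7)** For $|d|\ge2$, every finite-index subgroup of $\mathbb Z[1/d]^\times$ contains the kernel of reduction modulo some integer prime to $d$ [Ch].

We also use three standard facts. Finitely generated virtually free groups are subgroup separable and conjugacy separable [Dy]. Automorphisms of $F$ have finitely generated fixed subgroups [Ge]. If all finite-index subgroups of $N$ are conjugacy separable, then the centraliser $C_N(z)$ is dense in $C_{\widehat N}(z)$ for every $z\in N$ [Mi2].

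If $\alpha=i+N\beta$ with $i\in\mathbb Z$ and $\beta\in\widehat{\mathbb Z}$, then
$$(s^N)^\beta(r^N)^{-\beta}=s^{-i}(s^\alpha r^{-\alpha})r^i.\tag{1}$$
So in proving (D) we may replace $s,r$ by $s^N,r^N$.

**Lemma 2.1.** *Let $G$ be residually finite. Suppose that whenever $\chi(s)=\chi(r)\ne0$, the set $\{s^{Nj}r^{-Nj}:j\in\mathbb Z\}$ is closed for all sufficiently divisible $N$. Then (D) holds.*

*Proof.* Let $b=s^\alpha r^{-\alpha}\in G$. By (1), for each such $N$ we have $b=s^jr^{-j}$ for an integer $j\equiv\alpha \pmod N$. If $s,r$ have no common power, then $b$ determines $j$, so $\alpha=j$. ∎

**Proposition 2.2.** *The following groups are tame:*

(a) *hyperbolic virtually compact special groups, with any $\chi$;*

(b) *groups $V\rtimes\mathbb Z$ with $V=\ker\chi$ finitely generated and virtually free;*

(c) *the mapping torus $\mathbb Z[1/d]\rtimes\mathbb Z$ of multiplication by $d$ on $\mathbb Z$, for $|d|\ge2$.*

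*Proof.* (a) Use (K2) and Lemma 2.1, noting that $\{s^jr^{-j}\}=\langle s\rangle\langle r\rangle\cap\ker\chi$.

(b) Let $G=V\rtimes\mathbb Z$. Choose a finite-index normal subgroup $N$ with $F=N\cap V$ free. By (K1), all finite-index subgroups of $N$ are conjugacy separable.

Suppose that $C\le G$ and $C\cap V$ is finitely generated. Then $C=\bigcap CU$, where $U$ runs over the characteristic finite-index subgroups of $V$. Each $CU$ is closed, since $G/U$ is virtually cyclic. This applies also to the finite-index subgroups of $C$, so the closure of $C$ in $\widehat G$ is $\widehat C$.

Let $g,h$ be conjugate in $\widehat G$. Suppose first that $g$ has finite order. Since $V$ has finitely many conjugacy classes of torsion elements, some element outside $V$ centralises $g$. Hence $h$ is $\widehat V$-conjugate to a $G$-conjugate of $g$, and conjugacy separability of $V$ applies.

If $g$ has infinite order, we use centralisers as in [CZ]. Put $e=[G:N]$ and $z=g^e$. After conjugating $h$ in $G$, we may assume that $g,h$ are $\widehat N$-conjugate. After conjugating it further in $N$, we may assume that $h^e=z$. The conjugator then lies in $C_{\widehat N}(z)$, and so in the closure of $C=C_G(z)$.

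If $\chi(z)=0$, then $C\cap V$ and $C/\langle z\rangle$ are virtually cyclic. Otherwise $C\cap V$ is finitely generated by [Ge], and $(C\cap V)\times\langle z\rangle$ has finite index in $C$. In both cases $g,h$ are conjugate in $\widehat C$, and $C/\langle z\rangle$ is finitely generated and virtually free. So $chc^{-1}=gz^j$ for some $c\in C$. Taking $e$-th powers gives $j=0$.

For (D), it suffices to show that $\{s^jr^{-j}\}$ is closed when $s,r\in N$. An element $b\in G$ of its closure lies in $F$, and equals some $s^\alpha r^{-\alpha}$ in the completion of $G_0=F\rtimes\langle s\rangle$. Adding a letter as in [BMMV], form
$$G'=\langle G_0,y\mid ysy^{-1}=r\rangle=(F*\langle y\rangle)\rtimes\langle s\rangle .$$
Here $s^jys^{-j}=s^jr^{-j}y$, so $by=s^\alpha ys^{-\alpha}$ in $\widehat{G'}$. By (K1), $by$ is conjugate in $F*\langle y\rangle$ to some $s^jr^{-j}y$. Thus $b=s^jr^{-j}$.

(c) Let $R=\prod_{p\nmid d}\mathbb Z_p$. We claim that if $cd^\alpha=c'$ in $R$, with $c,c'\in\mathbb Z[1/d]$ and $c\neq0$, then $\alpha\in\mathbb Z$. Indeed, $c'/c\in\mathbb Z[1/d]^\times$, and by (K7) we have $d^\alpha=c'/c$ in the profinite completion of this group. The valuation at a prime dividing $d$ shows that a nonzero multiple of $\alpha$ is an integer. Hence so is $\alpha$.

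The claim settles conjugacy of elements of $\ker\chi$. Two elements with $\chi=k\ne0$ are conjugate if and only if they are conjugate in the virtually cyclic quotient by $(d^k-1)\mathbb Z[1/d]$. Finally, let $\chi(s)=\chi(r)=k\ne0$, and let $c=sr^{-1}\in\mathbb Z[1/d]$ be nonzero. If $s^\alpha r^{-\alpha}=b$, then $cd^{k\alpha}=c+(d^k-1)b$, so $\alpha\in\mathbb Z$. ∎

## 3. Reduction to train track maps

We prove Theorem B by induction on $\kappa(\Gamma,\mathcal A)=2m+l$.

If a group acts on a simplicial tree, freely on edges and with finite quotient, its nontrivial vertex stabilisers form a free factor system. Vertices with nontrivial stabiliser are called *special*. A *tree for* $(\Gamma,\mathcal A)$ is a minimal such tree giving the system $\mathcal A$. Its quotient graph has first Betti number $m$ and $l$ special vertices.

A map $f$ is *$\phi$-equivariant* if $f(\gamma x)=\phi(\gamma)f(x)$. It is a *train track map* if it sends vertices to vertices and every iterate is injective on every edge. Its *transition matrix* counts how often the image of each edge crosses each orbit of edges.

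If $\Lambda\le\Gamma$ is $\phi$-invariant and every element of $\Gamma$ is carried into $\Lambda$ by a power of $\phi$, then $M(\phi|_\Lambda)=M(\phi)$. We use this in the first two steps.

### Step 1: enlarging the factors

Write $\phi(a)=\gamma_i\theta_i(a)\gamma_i^{-1}$ for $a\in A_i$, with $\theta_i\colon A_i\to A_{\tau(i)}$ injective. Replace each $A_i$ by the direct limit of $A_i\to A_{\tau(i)}\to A_{\tau^2(i)}\to\cdots$. Each $\theta_i$ extends to an isomorphism between the new factors, and the same formulas extend $\phi$. This does not change $\kappa$, $M(\phi)$ or the peripheral tori. So we may assume:

**(R1)** $\phi(A)\in\mathcal A$ for all $A\in\mathcal A$.

### Step 2: passing to the image

**Lemma 3.1.** *Let $\Lambda=\phi(\Gamma)$. The nontrivial groups $\Lambda\cap A$, $A\in\mathcal A$, form a free factor system $\mathcal B$ of $\Lambda$, and $\kappa(\Lambda,\mathcal B)\le\kappa(\Gamma,\mathcal A)$. If equality holds, $\phi$ is an isomorphism $(\Gamma,\mathcal A)\to(\Lambda,\mathcal B)$.*

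*Proof.* We use Stallings folds. Let $T$ be a tree for $(\Gamma,\mathcal A)$. Consider the following data: a group $\Delta$ acting on a tree $S$, freely on edges and with finite quotient; a surjection $\Delta\to\Lambda$ that is injective on vertex groups; and an equivariant simplicial map $S\to T$. We start with $\Delta=\Gamma$, the map $\phi$, and a subdivision of $T$.

If $S\to T$ is not injective, it collapses an edge or identifies two edges with a common initial vertex. Two such edges lie in different orbits, because vertex groups inject and $\Lambda$ acts freely on edges. Perform the collapse or fold, and replace the resulting vertex group by its image in $\Lambda$. This gives new data with fewer orbits of edges.

The move identifies two vertices. If they lie in different orbits, then $m$ is unchanged, and either $l$ drops or neither the group nor its free factor system changes. If they lie in the same orbit, then $m$ drops by one and $l$ rises by at most one. So every move that changes the group or its system lowers $\kappa$.

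The process ends with $\Delta=\Lambda$ acting on a subtree of $T$. This subtree contains every vertex with nontrivial $\Lambda$-stabiliser. ∎

By (R1), each periodic factor of $(\Lambda,\mathcal B,\phi|_\Lambda)$ is $\phi(A)$ for a periodic $A\in\mathcal A$. Applying $\phi$ to an equation $\gamma\phi^p(A)\gamma^{-1}=A$ shows that $\phi(A)$ has the same period and return map in the two systems. So if $\kappa$ drops we are done by induction. We may assume:

**(R2)** $\phi$ is injective, and each nontrivial $\phi^{-1}(A)$, $A\in\mathcal A$, is a factor.

### Step 3: irreducibility

Suppose there is a free factor system $\mathcal B\neq\mathcal A,\{\Gamma\}$ such that each member of $\mathcal A$ lies in a member of $\mathcal B$, and $\phi$ maps each member of $\mathcal B$ into a member of $\mathcal B$. Write $\Gamma=B_1*\dots*B_{l'}*F_{m'}$ accordingly.

By Kurosh's theorem, the members of $\mathcal A$ inside $B_j$ form a free factor system of $B_j$, say of complexity $\kappa_j$. Moreover $\kappa(\Gamma,\mathcal A)=2m'+\sum\kappa_j$. Here $\kappa_j\ge1$, with equality only if $B_j\in\mathcal A$. So every $\kappa_j$, and also $\kappa(\Gamma,\mathcal B)$, is smaller than $\kappa(\Gamma,\mathcal A)$.

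The return map of a periodic $B_j$ defines a system on $B_j$. Since $B_j$ is malnormal, its peripheral tori are among the original ones. By induction its mapping torus is tame. A second use of induction, for $(\Gamma,\mathcal B,\phi)$, shows that $M(\phi)$ is tame. So we may assume:

**(R3)** There is no such $\mathcal B$. That is, the system is *irreducible*.

If $\Gamma\in\mathcal A$ there is nothing to prove, and if $\Gamma$ is cyclic Proposition 2.2 applies. We exclude these cases.

### Step 4: choosing a tree

We recall bounded cancellation. Let $f\colon T\to T'$ be an $L$-Lipschitz map of trees, and suppose there is $f'\colon T'\to T$ with $d(f'fx,x)\le c$ for all $x$. Then, with $C=2Lc$,
$$d(fy,[fx,fz])\le C\quad\text{whenever }y\in[x,z].\tag{2}$$
Indeed, the median of $fx,fy,fz$ has a preimage in each of $[x,y]$ and $[y,z]$, and these preimages are at most $2c$ apart.

**Proposition 3.2.** *If $\phi$ is not surjective, there is a tree for $(\Gamma,\mathcal A)$ with an injective $\phi$-equivariant train track map whose transition matrix is irreducible, with leading eigenvalue $\lambda>1$.*

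*Proof.* Let $S$ be any tree for $(\Gamma,\mathcal A)$, and let $S'$ be its minimal $\phi(\Gamma)$-invariant subtree. By (R2), $S'$ is again a tree for $(\Gamma,\mathcal A)$, with $\Gamma$ acting through $\phi$.

*Claim: $S'$ has more orbits of edges than $S$.*

The map $\phi(\Gamma)\backslash S'\to\Gamma\backslash S$ is onto. Otherwise, collapse all edges of $S$ outside one orbit that misses $S'$. The result defines an invariant system, different from $\{\Gamma\}$, with a member containing $\phi(\Gamma)$. By (R3) this system is $\mathcal A$, contrary to (R2).

If the two graphs had equally many edges, the map would be an isomorphism, since their Betti numbers agree. Both have $l$ special vertices, so by (R1) each vertex of $S'$ would have the same stabiliser in $\phi(\Gamma)$ as in $\Gamma$. Every edge of $S$ adjacent to $S'$ would then lie in $S'$. So $S'=S$ and $\phi(\Gamma)=\Gamma$, a contradiction. This proves the claim.

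Fix $S$ with unit edges, and an $L$-Lipschitz $\phi$-equivariant map $f_0\colon S\to S'\subset S$. There is an equivariant Lipschitz map back from $S'$, so (2) holds for some $C$. Let $S_k\subset S$ be the minimal $\phi^k(\Gamma)$-invariant subtree. It is a tree for $(\Gamma,\mathcal A)$ with at least $k$ orbits of edges. Composing $f_0$ with the nearest-point projection gives a $\phi$-equivariant map $f_k\colon S_k\to S_k$. It is $L$-Lipschitz and satisfies (2) with the same $C$.

The map $f_k$ sends each branch point $v$ within $C$ of a branch point. To see this, choose three loxodromic elements whose attracting ends lie in different directions at $v$. Their $\phi$-images are loxodromic by (R2). These images have distinct attracting ends, since $\phi$ is injective and loxodromics sharing an attracting end have equal positive powers. By (2), $f_kv$ is within $C$ of the centre of the resulting tripod.

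Choose equivariantly a branch point $\psi(v)$ within $C$ of $f_kv$. For special $v$ take $\psi(v)=f_kv$, which has infinite valence. If $v\in[u,w]$ and all three are branch points, then
$$d(\psi v,[\psi u,\psi w])\le3C.\tag{3}$$
Call the segments between consecutive branch points *natural edges*, and extend $\psi$ linearly over them. The number of their orbits is bounded in terms of $\kappa$, and $\psi$ is $(L+2C)$-Lipschitz.

Call a set of natural edges *invariant* if its union is $\Gamma$-invariant and it contains every natural edge crossed by the $\psi$-image of one of its members. The smallest invariant set containing all natural edges of length at most $3C$ consists of edges of length bounded independently of $k$. For large $k$ it is therefore proper. Enlarge it to a maximal proper invariant set, and collapse this set.

By (R3) we obtain a tree $T$ for $(\Gamma,\mathcal A)$, whose edges are the remaining natural edges, and $\psi$ induces $f\colon T\to T$. By maximality, $T$ has no nonempty proper invariant set of edges. So $f$ collapses no edge, since otherwise it would collapse all of them, contrary to (R2). The transition matrix is therefore irreducible.

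Suppose that the $\psi$-images of two distinct natural edges share a natural edge $\epsilon$. Write the two edges as $[u,v]$ and $[v',w]$, with $u,v,v',w$ in order on a geodesic. Then $\epsilon$ separates $\psi v$ from $\psi u$ and from one of $\psi v',\psi w$. By (3), $\epsilon$ has length at most $3C$, so it was collapsed. Hence $f$ is injective.

If $\lambda=1$, then $f$ sends edges to edges, contrary to the claim applied to $T$. ∎

If $\phi$ is surjective, we use (K6) instead. In both cases, give $T$ the edge lengths supplied by a Perron–Frobenius eigenvector. We obtain an object of the following kind.

**Definition.** A **model** consists of a group $\Gamma$ acting on a metric simplicial tree $T$, freely on edges and with finite quotient, an injective endomorphism $\phi$, and a $\phi$-equivariant train track map $f$ stretching every edge linearly by $\lambda\geq1$. We require $\phi(\Gamma_v)=\Gamma_{fv}$ for special $v$, and one of the following:

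- **Type I:** $f$ is injective and $\lambda>1$.
- **Type II:** $\phi$ is an automorphism and $\lambda>1$.
- **Type III:** $\phi$ is an automorphism and $\lambda=1$, so that $f$ is an automorphism of $T$.

The definition allows torsion in $\Gamma$, as will be needed in §5.

## 4. The geometry of a model

Fix a model, and put $G=M(\phi)$. The monoid $G^+=\{\gamma t^k:\gamma\in\Gamma,\ k\ge0\}$ acts on $T$, with $\gamma t^k$ acting as $\gamma f^k$. Any finite set of elements with $\chi\ge0$ is conjugated into $G^+$ by a power of $t$.

A *germ* is a direction at a point of $T$. The group $\Gamma$ acts freely on germs, so $f$ never identifies distinct germs in the same $\Gamma$-orbit. A *turn* is a pair of distinct germs at one point. It is *illegal* if some $f^j$ identifies the two germs. A segment with no illegal turn is *legal*, and $f^j$ stretches it by $\lambda^j$.

A point or germ is *periodic* if it is fixed by some $g\in G^+$ with $\chi(g)>0$. Equivalently, its $\Gamma$-orbit is periodic under $f$. In type III we apply this term only to vertices and germs at vertices.

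The map $f$ is injective on periodic germs and on periodic points. Indeed, it is injective on their orbits, and within an orbit we use the injectivity of $\phi$ and the equality $\phi(\Gamma_v)=\Gamma_{fv}$. In types II and III it is bijective on these sets, so all of $G$ acts on them. The stabiliser of a periodic germ is then infinite cyclic, and its image under $\chi$ is generated by the period of the germ's orbit.

### 4.1. The limit tree (types I and II)

Inequality (2) holds, with $C=0$ in type I, and using a $\phi^{-1}$-equivariant Lipschitz map $f'$ in type II. Put $C_0=2C/(\lambda-1)$ and
$$d_\infty(x,y)=\lim_{j}\lambda^{-j}d(f^jx,f^jy).$$
The sequence is non-increasing. Write $x\approx y$ if $d_\infty(x,y)=0$. The quotient $T_\infty=T/{\approx}$ is an $\mathbb R$-tree on which $\Gamma$ acts isometrically. Let $\|\gamma\|$ denote translation length on $T_\infty$. Each $g\in G^+$ multiplies $d_\infty$ by $\lambda^{\chi(g)}$, and $\|\phi(\gamma)\|=\lambda\|\gamma\|$. In type I, $T_\infty=T$.

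Let $I(x,y)$ be the number of illegal turns of $[x,y]$.

**Lemma 4.1.**

(a) *$I(fx,fy)\le I(x,y)$. If equality holds, the image of the $i$-th maximal legal segment of $[x,y]$ contains the $i$-th maximal legal segment of $[fx,fy]$.*

(b) *$d_\infty(x,y)\ge d(x,y)-C_0I(x,y)$. In particular, $x\approx y$ if and only if $d(f^jx,f^jy)$ is bounded.*

(c) *Legal subsegments of $[x,y]$ have length at most $d_\infty(x,y)+C_0$.*

(d) *A nontrivial element of $\Gamma$ fixes at most one point of $T_\infty$.*

*Proof.* (a) Let the illegal turns be at $y_1,\dots,y_I$, and put $y_0=x$, $y_{I+1}=y$. Let $m_i$ be the projection of $fy_i$ to $[fx,fy]$. Each nondegenerate $[m_i,m_{i+1}]$ lies in $f[y_i,y_{i+1}]$ and is legal. So the sequence $m_i$ cannot pass an illegal turn without stopping at it. Both assertions follow.

(b) By (2), $d(fx,fy)\ge\lambda d(x,y)-2CI(x,y)$. Iterate, using (a).

(c) By (2), a legal subsegment of length $\ell$ gives one of length at least $\lambda\ell-2C$ in $[fx,fy]$. Iterate.

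(d) Suppose that $\gamma x\approx x$, $\gamma y\approx y$ and $x\not\approx y$. Then $\phi^j(\gamma)$ moves $f^jx$ and $f^jy$ by bounded amounts. The segment between these points becomes arbitrarily long and has boundedly many illegal turns. As edge stabilisers are trivial, $\phi^j(\gamma)$ must be loxodromic on $T$ for large $j$, with bounded translation length and arbitrarily long legal segments in its axis. For large $j$ the axis is therefore legal. So $\|\gamma\|>0$, a contradiction. ∎

### 4.2. Links and chains (types II and III)

In type II, a **link** is a segment with exactly one illegal turn whose endpoints are both fixed by one element $r\in G^+$ with $\chi(r)>0$. In type III, a link is an edge, and we declare $x\approx y$ for all vertices.

A **chain** is a geodesic that is a concatenation of links. Their endpoints are its *junctions*. A **chain axis** of $g\in G$ is a bi-infinite chain whose links are shifted nontrivially by $g$.

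**Lemma 4.2.**

(a) *Links have bounded length. Two chains that contain a common half-line have the same links far along it.*

(b) *$G$ acts on links and on chains, compatibly with its action on their endpoints and end germs.*

(c) *In type II, if $x\approx y$, then for all large $j$ the segment $[f^jx,f^jy]$ is a point or a chain.*

(d) *If $x\approx y$ are distinct periodic points, then $[x,y]$ is a chain.*

*Proof.* Type III is clear, so consider type II. Call $[x,y]$ a *vee* if $I(x,y)=1$, $x\approx y$, and no $f^j$ identifies $x$ with $y$. Every link is a vee.

The two legal legs of a vee have the same length, because $d_\infty=d$ on each. The total length is at most $C_0$ by Lemma 4.1(b). The segment $[fx,fy]$ is again a vee, and its end germs are the images of the original end germs.

The $f^j$-images of the two legs thus coincide except for terminal parts of length at most $C_0/2$. So two interior points of the legs at equal distance from the illegal turn are eventually identified. Consequently no vee properly contains another.

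The element $r$ in the definition of a link fixes its end germs. Distinct periodic germs form a legal turn, so the links of a chain correspond to its illegal turns. By the previous paragraph, each link is determined by the geodesic and its illegal turn. This proves (a).

Elements of $G^+$ send links to links. Any $g\in G$ acts on the endpoints and end germs of a link as $gr^N\in G^+$ does, for large $N$. A concatenation of links is geodesic exactly when the two germs at each junction are distinct, and $G$ preserves this condition. This proves (b).

*There are finitely many $\Gamma$-orbits of vees.* A germ is eventually identified with at most one germ in each $\Gamma$-orbit. So there are finitely many orbits of illegal turns. Starting at one, follow the two legs at equal speed. A choice arises only when one of the current points is a vertex, which happens boundedly often. The two current points are distinct and eventually identified. Since $f$ is injective on special vertices, one of them is not special, and so has finite valence. There are finitely many choices of outgoing germ there, and each leaves finitely many choices at the other point. Hence there are finitely many possibilities for the smallest edge path containing the vee, and that path determines the vee.

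It follows that all high iterates of a vee are links.

For (c), iterate until $I(f^jx,f^jy)$ is constant. If it is zero, the segment is a point. Otherwise, Lemma 4.1(a) and nested intervals give a point $z_i$ in the $i$-th maximal legal segment whose iterates all lie in the corresponding legal segments. Take the first and last of these points to be $x$ and $y$. Then $z_i\approx z_{i+1}$, and each $[z_i,z_{i+1}]$ either becomes a point under iteration or is a vee. This proves (c). Statement (d) follows from (b) and (c). ∎

**Lemma 4.3.** *Let $g\in G$, and let $y$ be periodic with $gy\approx y$. Either a positive power of $g$ fixes a periodic point $y'\approx y$, or $g$ has a chain axis whose junctions are $\approx y$.*

*Proof.* Type III is the classification of tree automorphisms. In type II, write $\delta\sim\delta'$ if the periodic germs $\delta,\delta'$ are equal or are the end germs of a link.

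This relation is transitive. Let $[x,z]$ and $[x,z']$ be distinct links with the same germ $\delta$ at $x$, and with illegal turns at $w$ and $w'$. The stabiliser of $\delta$ is cyclic, so one element $r$ with $\chi(r)>0$ fixes $x,z,z'$. Both $[x,w]$ and $[x,w']$ lie in the image of a short segment representing $\delta$ under a high power of $r$. So we may assume that $w\in[x,w']$.

If $w=w'$, then $[z,z']$ lies in the union of two legal legs of equal length. If $w\ne w'$, the germs at $w$ towards $z$ and towards $x$ are eventually identified, so those towards $z$ and towards $w'$ form a legal turn. In both cases $[z,z']$ has at most one illegal turn and retains the given germs at $z,z'$. Since $z\approx z'$, it is a link.

Form a bipartite graph whose vertices are the periodic points and the $\sim$-classes. Each periodic germ is an edge joining its base point to its class. Reduced paths give chains, so this graph is a forest. By Lemma 4.2(d), $g$ preserves the component of $y$.

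If $g$ is loxodromic there, it has a chain axis. If it fixes a periodic point, we are done. Suppose it fixes the class of a germ $\delta$. Equivalent germs have the same image in $T_\infty$, so by Lemma 4.1(d) the stabiliser of this class meets $\Gamma$ trivially. That stabiliser is therefore cyclic, and contains the stabiliser of $\delta$ with finite index. So a power of $g$ fixes $\delta$. ∎

## 5. Fillings

From now on the model is the one produced in §3, and the peripheral tori are tame.

For a periodic point $v$, choose $t_v\in G^+$ fixing $v$ with $\chi(t_v)>0$ minimal, and put $H_v=\Gamma_v\rtimes\langle t_v\rangle$. This group contains every element of $G^+$ fixing $v$. It is infinite cyclic or a peripheral torus, so it is tame. Every factor is conjugate in $G$ into some $H_v$. Hence $G$ is finitely generated.

For periodic $v$, let $K_v^n$ be the intersection of $\Gamma_v$ with all subgroups of index at most $n$ in $H_v$. For other special vertices, define $K^n_v$ by pulling back along $\phi^j\colon\Gamma_v\to\Gamma_{f^jv}$ for large $j$. This family is $\Gamma$-equivariant, and $\phi(K_v^n)=K_{fv}^n$ for special $v$.

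Let $N_n$ be the subgroup generated by all the $K_v^n$. Put
$$\Gamma_n=\Gamma/N_n,\qquad T_n=N_n\backslash T,\qquad G_n=M(\phi_n),$$
where $\phi_n$ and $f_n$ are the induced maps. Then $T_n$ is the Bass–Serre tree of the graph of finite groups $\Gamma_v/K_v^n$, with trivial edge groups and underlying graph $\Gamma\backslash T$. We use the same letters for points and group elements as for their images.

**Lemma 5.1.**

(a) *Any given finite subtree of $T$ embeds in $T_n$ for large $n$, and any given legal turn remains legal. An illegal turn whose germs remain distinct remains illegal.*

(b) *For large $n$, $(\Gamma_n,T_n,\phi_n,f_n)$ is a model of the same type, with the same $\lambda$ and $C$.*

(c) *In types I and II, the limit pseudometrics satisfy $d^n_\infty\le d_\infty$ and $d^n_\infty\to d_\infty$ pointwise. Likewise $\|\gamma\|_n\le\|\gamma\|$ and $\|\gamma\|_n\to\|\gamma\|$.*

(d) *In types II and III, given a finite chain, all its $G$-translates map isomorphically to chains for large $n$. In particular, a chain axis maps to a chain axis for large $n$.*

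*Proof.* (a) Two germs at $v$ are identified in $T_n$ exactly when they differ by $K_v^n$. These groups decrease to the trivial group, since $H_v$ is residually finite. This gives the first assertion.

Given a legal turn, iterate until both germs are periodic, and take $n$ so large that these two germs remain distinct. If a power of $f_n$ identified them, they would lie in one orbit, and so differ by a nontrivial element of a vertex group. This is impossible, since $\phi_n$ is injective on vertex groups. The last assertion is clear.

(b) The images of edges cross finitely many orbits of turns, so $f_n$ is a train track map by (a). In types II and III, $\phi(N_n)=N_n$, so $\phi_n$ is an automorphism. The map $f'$ used for (2) also descends, and so does the constant $C$.

In type I, (a) gives local injectivity of $f_n$ at non-special vertices. At a special vertex $v$, germs in different $\Gamma_v$-orbits have images in different $\Gamma_{fv}$-orbits, because $f$ is injective and $\phi(\Gamma_v)=\Gamma_{fv}$. Within one orbit, use the injectivity of $\phi_n$ on vertex groups. So $f_n$ is injective, and hence so is $\phi_n$.

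(c) The inequalities hold because $T\to T_n$ is 1-Lipschitz. Fix $j$. By (a) and Lemma 4.1(b), applied in $T_n$ to $[f^jx,f^jy]$, we have for large $n$
$$d^n_\infty(x,y)\ge d_\infty(x,y)-\lambda^{-j}C_0I(x,y).$$
For translation lengths use $\|\gamma\|=\max\{0,d_\infty(x,\gamma^2x)-d_\infty(x,\gamma x)\}$.

(d) The $G$-orbit of a link is a finite union of $\Gamma$-orbits. So by (a) all translates of the given links map to links. The two germs at each junction remain distinct for large $n$. So do all their translates, because $G_n$ acts on the periodic germs of $T_n$. ∎

We always take $n$ large enough for (b), and use the following consequences freely.

- A nontrivial element of $G$ is nontrivial in $G_n$ for large $n$.
- The axis of a loxodromic element of $\Gamma$ maps isometrically onto its axis in $T_n$ for large $n$.
- Every finite quotient of $G$ factors through $G_n$ for large $n$.
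- The kernel of $H_v\to G_n$ is $K_v^n$. So every finite quotient of $H_v$ factors through the image of $H_v$ in $G_n$ for large $n$.

**Proposition 5.2.** *$G_n$ is tame for all large $n$. In type I it is hyperbolic and virtually compact special. In particular, $G$ is residually finite.*

*Proof.* Types II and III follow from Proposition 2.2(b). Consider type I. Call a turn *taken* if it is crossed by some $\gamma f^j(e)$, with $e$ an edge. As the transition matrix is irreducible and $\lambda>1$, every germ at a vertex belongs to a taken turn.

*Some germ belongs to two taken turns.* Otherwise every edge lies in a unique line all of whose turns are taken, and $f$ maps such lines to such lines. The incidence graph of these lines and the vertices of $T$ is a tree with finite quotient. Since $\Gamma$ is torsion-free, its edge stabilisers are trivial, and the stabiliser of each line is generated by a loxodromic element. The line stabilisers and $\mathcal A$ thus form an invariant free factor system larger than $\mathcal A$. By (R3), $\Gamma$ is cyclic, which we excluded.

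Take $n$ so large that these two turns remain distinct in $T_n$.

Choose a fully invariant free subgroup $F_0$ of finite index in $\Gamma_n$, and put $F=\bigcup_j\phi_n^{-j}(F_0)$. This subgroup is normal and torsion-free, so it acts freely on $T_n$. The map $\phi_n$ induces an automorphism of $Q=\Gamma_n/F$. Hence $M(\phi_n^p|_F)$ has finite index in $G_n$ for each $p\geq1$.

*Hyperbolicity.* Suppose that $\phi_n^k(u)$ is conjugate to $u^d$, with $1\ne u\in F$. Let $L$ be the axis of $u$. The lines $\gamma f_n^j(L)$ form finitely many orbits, so they are axes of elements of bounded translation length. Distinct lines of this family have bounded overlap, because a long overlap forces the two elements to commute. But $f_n$ maps the family injectively to itself and stretches overlaps by $\lambda$. So distinct lines share no edge.

By irreducibility of the matrix, the lines cover $T_n$. Thus every taken turn lies in one of them, and no germ belongs to two taken turns. This contradiction and (K4) show that $G_n$ is hyperbolic.

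*Virtual specialness.* The map $f_n$ induces an immersion of the finite graph $Y=F\backslash T_n$. Consider the directed graphs of the transition matrices of $Y$ and of $\Gamma_n\backslash T_n$. The fibres of the first over the second are free transitive $Q$-sets. Each arrow downstairs induces a map of fibres that is equivariant for an automorphism of $Q$, and so is bijective. Every arrow downstairs lies in a directed cycle, so the same is true upstairs.

Hence some power $f_n^p$ has a block diagonal transition matrix on $Y$, with strictly positive blocks. The blocks span connected invariant subgraphs $Y_1,\dots,Y_q$ meeting only in vertices. Increase $p$ so that each contains a fixed vertex. The mapping torus group of $f_n^p|_{Y_i}$ is hyperbolic by (K4), and virtually compact special by (K5) and (K3).

The mapping torus of $f_n^p$ on $Y$ is obtained by gluing these mapping tori along the mapping tori of the finite vertex sets. Each component of the latter is homotopy equivalent to a circle on which $\chi\ne0$. So $M(\phi_n^p|_F)$ is the fundamental group of a finite graph of virtually compact special hyperbolic groups with infinite cyclic edge groups. Cyclic subgroups are quasiconvex, so (K3) and Proposition 2.2(a) finish the proof. ∎

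## 6. Property (D)

**Proposition 6.1.** *$G$ satisfies (D).*

*Proof.* Suppose that $\chi(s)=\chi(r)=k\ne0$, that $\alpha\notin\mathbb Z$ and $b=s^\alpha r^{-\alpha}\in G$, and that $s,r$ have no common power. Inverting and conjugating, we may assume that $k>0$, $s,r\in G^+$ and $b\in\Gamma$.

Put $b_j=s^jr^{-j}\in\Gamma$ for $j\ge0$, and $c=b_1\ne1$. By Proposition 5.2, $s$ and $r$ have a common power in $G_n$ for every large $n$. So the sequence $b_j$ is periodic in each such $G_n$.

**Step 1: there is a periodic point $y$ with $sy\approx y\approx ry$.**

In type III any vertex will do. Otherwise put $\mu=\lambda^k>1$, fix a vertex $o$, and write $|\gamma|=d_\infty(o,\gamma o)$ and $|\gamma|_n=d^n_\infty(o,\gamma o)$. Since $b_{j+1}=(sb_js^{-1})c$,
$$|b_{j+1}|_n\ge\mu|b_j|_n-D,\qquad\text{where } D=2d(o,so)+d(o,co).$$
By periodicity, $|b_j|_n\le D/(\mu-1)$ for all $j$. By Lemma 5.1(c), $|b_j|$ is bounded.

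So $|c_j|$ is bounded, where $c_j=s^jcs^{-j}=b_{j+1}b_j^{-1}$. Since $\|c_j\|=\mu^j\|c\|$, we have $\|c\|=0$. Choose $y\in T$ with $cy\approx y$, taking the fixed vertex of $c$ if there is one.

By Lemma 4.1(d), the class of $s^jy$ is the only fixed point of $c_j$ in $T_\infty$. Thus $|c_j|=2d_\infty(o,s^jy)$. It follows that $d_\infty(s^jy,s^{j+1}y)=\mu^jd_\infty(y,sy)$ is bounded. Hence $sy\approx y$, and $ry=c^{-1}sy\approx y$.

In type I this says that $s$ and $r$ fix $y$. In type II, either $y$ is a vertex, or $c$ is loxodromic and Lemma 4.2(c) turns $[y,cy]$ into a chain. In both cases $s^jy$ is periodic for large $j$, and we replace $y$ by it.

**Step 2: positive powers of $s$ and $r$ fix periodic points $v$ and $w$, respectively, with $v\approx w$.**

In type I take $v=w=y$. In the other types apply Lemma 4.3. By symmetry it suffices to rule out a chain axis $L$ of $s$ with a junction $z\approx y$.

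Let $z'\approx y$ be either a periodic point fixed by a power of $r$, or a junction of a chain axis $L'$ of $r$. Fix a large $n$, and let $x=s^N=r^N$ in $G_n$. The segment $[z,z']$ is a point or a chain. So the distances $d(x^jz,x^jz')$ in $T_n$ are bounded for $j\in\mathbb Z$.

The points $x^jz$ run to both ends of the line $L$ in $T_n$. So $z'$ is not fixed by a power of $r$, and $L,L'$ have the same image in $T_n$. These images agree as chains, by Lemma 4.2(a) and $x$-invariance. Since $s^N=r^N$, the elements $s,r$ shift this chain equally. Thus $c$ fixes a germ, and $c=1$ in $\Gamma_n$. This is false for large $n$.

**Step 3: the contradiction.**

Choose $v,w$ as in Step 2 so that $[v,w]$ has as few links as possible. By (1) we may pass to powers so that $sv=v$ and $rw=w$. If $v\ne w$, we may also assume that the endpoints of the first link of $[v,w]$ are fixed by some $s_1$ with $\chi(s_1)=\chi(s)$. No powers are needed in type I, so we still have $b\in\Gamma$.

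By periodicity, choose positive integers $j_n\to\alpha$ in $\widehat{\mathbb Z}$ with $s^{j_n}=br^{j_n}$ in $G_n$. Then
$$s^{j_n}v=v,\qquad s^{j_n}w=bw\qquad\text{in }T_n.\tag{4}$$

Suppose that $v=w$. Then $b$ fixes $v$ in $T_n$ for all large $n$, so $b\in\Gamma_v$. The equations $s^{j_n}r^{-j_n}=b$ in $G_n$ give $s^\alpha r^{-\alpha}=b$ in $\widehat{H_v}$. This contradicts (D) for $H_v$.

Suppose that $v\ne w$. By (4), $v\neq bw$. Let $\delta$ and $\delta'$ be the initial germs of $[v,w]$ and $[v,bw]$. By (4) and Lemma 5.1(a),(d), we have $s^{j_n}\delta=\delta'$ in $T_n$ for large $n$. The element $s^{j_n}s_1^{-j_n}\in\Gamma_v$ therefore carries $\delta$ to $\delta'$ in $T_n$.

Hence $\delta'=a\delta$ for some $a\in\Gamma_v$, and $s^{j_n}s_1^{-j_n}=a$ in $G_n$ for all large $n$. So $s^\alpha s_1^{-\alpha}=a$ in $\widehat{H_v}$. By (D) for $H_v$, the elements $s,s_1$ have a common power. It fixes the far endpoint of the first link, contrary to minimality. ∎

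## 7. Conjugacy separability

### 7.1. Elements with chain axes

**Lemma 7.1.** *In types II and III, let $g,h$ have chain axes $L_g,L_h$. Suppose that for infinitely many $n$ there is $x_n\in G_n$ with $x_nhx_n^{-1}=g$ that carries a link of $L_h$ to a link of $L_g$ in $T_n$. Then $g,h$ are conjugate in $G$.*

*Proof.* Multiply $x_n$ by powers of $g$ on the left and $h$ on the right, and pass to a subsequence. We may then assume that $x_n\delta'=\delta$ for fixed periodic germs $\delta,\delta'$ of $T$.

The $G$-orbit of a periodic germ is determined by its $f$-cycle in $\Gamma\backslash T=\Gamma_n\backslash T_n$. So $x\delta'=\delta$ for some $x\in G$. Replace $h$ by $xhx^{-1}$ and $x_n$ by $x_nx^{-1}$. Now $x_n=r^{j_n}$, where $r$ generates the stabiliser of $\delta$ in $G$.

Let $\alpha\in\widehat{\mathbb Z}$ be a limit point of $(j_n)$. Then $r^\alpha hr^{-\alpha}=g$ in $\widehat G$, that is,
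$$r^\alpha(hrh^{-1})^{-\alpha}=gh^{-1}.$$
By Proposition 6.1, either $\alpha\in\mathbb Z$ or some $r^N$ commutes with $h$. In the second case we may replace $\alpha$ by an integer congruent to it modulo $N$. ∎

### 7.2. Elements outside the kernel of $\chi$

Fix $k>0$. A *state* is a pair $(u,g)$, where $u$ is a vertex and $g\in\Gamma t^k$. The group $\Gamma$ acts on states by $\gamma(u,g)=(\gamma u,\gamma g\gamma^{-1})$.

Let $\nu_g(u)$ be the neighbour of $u$ in the direction of $gu$, or $u$ itself if $gu=u$. The **trajectory** of the state is the sequence $u_i=\nu_g^i(u)$. Either it follows a geodesic ray, or it follows a finite geodesic and then stops or oscillates on its last edge.

We make the same definitions in $T_n$. By Lemma 5.1(a), any finite initial part of a trajectory maps to the initial part of the trajectory in $T_n$ for large $n$.

**Lemma 7.2.** *Every trajectory is of one of the following kinds.*

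- **Finite:** *it visits finitely many vertices.*
- **Long:** *$\lambda>1$ and it is a ray containing arbitrarily long legal segments.*
- **Axial:** *it is a ray whose tail is a forward half of a chain axis of $g$.*

*For large $n$, a finite or axial trajectory maps isomorphically onto the whole trajectory in $T_n$.*

*Proof.* The classification is clear in types I and III. In type II, suppose that the trajectory is a ray $R$ with bounded legal segments. Let its illegal turns be at $y_1<y_2<\cdots$, and let $m_i$ be the projection of $gy_i$ to $R$. By the definition of a trajectory, $m_i>y_i$.

Put $\theta(i)=\max\{j:y_j\le m_i\}$, so that $\theta(i)\ge i$. The segment $[m_i,m_{i+1}]$ is legal, so $m_{i+1}\le y_{\theta(i)+1}$. Thus $\theta(i)-i$ is non-increasing, and is eventually a constant $c$. It follows that $m_i=y_{i+c}$ for large $i$, and that $c\ge1$.

Hence $g[y_i,y_{i+1}]\supseteq[y_{i+c},y_{i+c+1}]$ for large $i$. Nested intervals give a point $z$ with $g^jz\in[y_{i+jc},y_{i+jc+1}]$ for all $j\ge0$. These points move monotonically to infinity along $R$ in bounded steps. So $z\approx gz$, and these two points are never identified. By Lemma 4.2(c), $[g^jz,g^{j+1}z]$ is a chain for large $j$. Its $\langle g\rangle$-translates form a chain axis containing a tail of $R$.

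For the last assertion, by Lemma 5.1(a),(d) it suffices to show that in any model a trajectory on a chain axis of $g$ runs forward along it. This is clear in type III. In type II, let $u$ be a non-terminal point of a link $\sigma$ of the axis. The $g$-image of a leg of $\sigma$ is legal and starts with the corresponding leg of the link $g\sigma$. It cannot follow the axis through the illegal turn. So $gu$ projects to a point of $g\sigma$, which lies ahead of $u$. ∎

Say that states $(u,g)$ and $(v,h)$ **merge in $T_n$** if there is $x\in\Gamma_n$ with $xhx^{-1}=g$ such that the $g$-trajectories of $u$ and $xv$ meet.

**Lemma 7.3.** *If $(u,g)$ and $(v,h)$ merge in $T_n$ for infinitely many $n$, then $g,h$ are conjugate in $G$.*

*Proof.* First suppose that the two states lie in the same $\Gamma_n$-orbit for infinitely many $n$. After a translation, $u=v$, and $a_nha_n^{-1}=g$ in $G_n$ for some $a_n\in\Gamma_u$.

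If $gu=u$, then also $hu=u$. So $g,h\in H_u$ are conjugate in every finite quotient of $H_u$, and hence in $H_u$. If $gu\ne u$, then in $T_n$ the element $a_n$ carries the first edge of $[u,hu]$ to the first edge of $[u,gu]$. So $a_n$ agrees in $\Gamma_n$ with the unique $a\in\Gamma_u$ that does this in $T$. Therefore $aha^{-1}=g$.

In general, let $x_n$ witness the merging in $T_n$. The two trajectories and the segment $[u,x_nv]$ are pairwise intersecting subtrees, so they have a common vertex $w_n$.

*If either trajectory is finite or long, it reaches $w_n$ in a time bounded independently of $n$.* This is clear for a finite trajectory. If $\lambda>1$, put $\mu=\lambda^k$. Then
$$\mu\, d^n_\infty(u,x_nv)=d^n_\infty(gu,x_nhv)\le d^n_\infty(u,x_nv)+d(u,gu)+d(v,hv).$$
By Lemma 4.1(c), legal subsegments of $[u,x_nv]$ have length at most some $\ell_0$ independent of $n$. A long trajectory has a fixed initial part containing a legal segment longer than $\ell_0$. This part persists in $T_n$ for large $n$, so $w_n$ occurs within it.

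If neither trajectory is axial, then along a subsequence two fixed states $(u_i,g)$ and $(v_j,h)$ lie in the same $\Gamma_n$-orbit. The first part of the proof applies.

Suppose that the trajectory of $(u,g)$ is axial. In $T_n$ it is infinite and, in type II, has legal segments of length bounded independently of $n$. The other trajectory therefore is not finite. Nor is it long: it would join the first within a bounded time, and after that time it would contain too long a legal segment for large $n$.

So both are axial. In $T_n$ the chain axes $L_g$ and $x_nL_h$ share a half-line, and hence a link. Apply Lemma 7.1. ∎

**Proposition 7.4.** *If $g,h$ are conjugate in $\widehat G$ and $\chi(g)\ne0$, then they are conjugate in $G$.*

*Proof.* We may assume that $g,h\in\Gamma t^k$ with $k>0$. By Proposition 5.2 they are conjugate in $G_n$ for large $n$. So some $t^agt^{-a}$ is $\Gamma_n$-conjugate to some $t^bht^{-b}$, with $a,b\ge0$. Increasing both exponents, we may take $k\mid a$.

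For any $g'=\gamma t^k$ we have $t^kg't^{-k}=\gamma^{-1}g'\gamma$. So we may take $a=0$ and $0\le b<k$. After replacing $h$ by a conjugate, $g$ and $h$ are $\Gamma_n$-conjugate for infinitely many $n$.

Call a pair $(e,g')$, with $e$ an edge and $g'\in\Gamma t^k$, *exceptional* if $e\subseteq g'(e)$. There are finitely many $\Gamma$-orbits of exceptional pairs, since $f^k(e)$ has finitely many edges and $\Gamma$ acts freely on edges. Every exceptional pair in $T_n$ is the image of one in $T$: lift $e$ and $g'$, and correct $g'$ by an element of $N_n$.

If the edge $e=[u,v]$ is not exceptional for $g'$, then $\nu_{g'}(u)=v$ or $\nu_{g'}(v)=u$. So the trajectories of its endpoints meet.

Fix a vertex $o$. Let $\Sigma$ be the finite set consisting of $(o,g)$, $(o,h)$, and the two endpoint states of one exceptional pair from each orbit. By Lemma 7.3 we can choose $n$ with both of these properties:

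- $xhx^{-1}=g$ for some $x\in\Gamma_n$;
- any two states of $\Sigma$ that merge in $T_n$ have $G$-conjugate second coordinates.

Remove from $[o,xo]\subset T_n$ the open edges that are exceptional for $g$. In each remaining piece, the $g$-trajectories of the two endpoints meet. Each endpoint state is $\Gamma_n$-equivalent to a member of $\Sigma$. For the two ends of an exceptional edge, these members may be chosen with the same second coordinate.

We obtain a sequence in $\Sigma$ from $(o,g)$ to $(o,h)$ in which consecutive states either merge in $T_n$ or have the same second coordinate. Hence $g,h$ are conjugate in $G$. ∎

### 7.3. Elements of the kernel of $\chi$

**Proposition 7.5.** *If $g,h$ are conjugate in $\widehat G$ and $\chi(g)=0$, then they are conjugate in $G$.*

*Proof.* By residual finiteness and conjugation, we may assume that $g,h$ are nontrivial elements of $\Gamma$. For large $n$, choose $x_n\in G_n$ with $x_nhx_n^{-1}=g$. Elliptic elements have finite order in $G_n$, while loxodromic ones have infinite order for large $n$. So $g,h$ are both elliptic or both loxodromic on $T$.

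**The elliptic case.** Let $v,w$ be the vertices fixed by $g,h$. Write $x_n=t^{-a}\gamma t^b$ with $a,b\geq0$ and $\gamma\in\Gamma_n$. A nontrivial element fixes at most one vertex, so $\gamma f^bw=f^av$ in $T_n$. Thus $f^av$ and $f^bw$ lie in one $\Gamma$-orbit. After conjugating $g$ and $h$, we may assume that $v=w$ and that $v$ is periodic.

Now, for each $n$, increase $a$ and $b$ equally so that $f^av\in\Gamma v$. Then also $f^bv\in\Gamma v$. Write $t^a=\gamma_1h_1$ and $t^b=\gamma_2h_2$, with $\gamma_i\in\Gamma$ and $h_i\in H_v$. The element $\gamma_1^{-1}\gamma\gamma_2$ fixes $v$ in $T_n$. So $x_n$ lies in the image of $H_v$. Hence $g,h$ are conjugate in every finite quotient of $H_v$, and so in $H_v$.

**The loxodromic case.** We first observe:

> $(*)$ If $g,h$ are $\Gamma_n$-conjugate for infinitely many $n$, then they are $\Gamma$-conjugate.

Indeed, after multiplication by a power of $g$, the conjugator carries a fixed edge of the axis of $h$ to one of finitely many edges of the axis of $g$. So it is the image of one of finitely many elements of $\Gamma$. One of these works for infinitely many $n$, and hence in $\Gamma$.

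*Type I.* Fix $n_0$ such that $G_{n_0}$ is hyperbolic and $g$ has infinite order in it. Then $\langle g\rangle$ has finite index in its centraliser there. Multiplying $x_n$ by powers of $g$ and passing to a subsequence, we may assume that the image of $x_n$ in $G_{n_0}$ is constant. Conjugating $h$ by a lift of this image, we may assume that the image is trivial. Conjugate everything by a power of $t$ so that again $g,h\in\Gamma$.

Now $\chi(x_n)=0$, so $x'=t^ax_nt^{-a}\in\Gamma_n$ for some $a\geq0$. Since $f_n$ is injective, the axis of $\phi^a(g)$ in $T_n$ is the $f_n^a$-image of the axis of $g$, and likewise for $h$. Choose $y$ on the axis of $h$ such that $f_n^ay$ is not a vertex. Then $x'f_n^ay=f_n^ay'$ for some $y'$ on the axis of $g$.

The element $x'$ is trivial in $\Gamma_{n_0}$, and $f_{n_0}$ is injective. So $y,y'$ have the same image in $T_{n_0}$. Hence $y'=\gamma y$ for some $\gamma\in\Gamma_n$. Freeness on edges gives $x'=\phi_n^a(\gamma)$, that is, $x_n=\gamma\in\Gamma_n$. Apply $(*)$.

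*Type II, with $\|g\|$ or $\|h\|$ positive.* Here $g$ is $\Gamma_n$-conjugate to $\phi^{j_n}(h)$, where $j_n=\chi(x_n)$. So $\|g\|_n=\lambda^{j_n}\|h\|_n$. By Lemma 5.1(c), both $\|g\|$ and $\|h\|$ are positive, and $j_n$ is bounded. Pass to a subsequence with $j_n=j$, and apply $(*)$ to $g$ and $\phi^j(h)$.

*Type II with $\|g\|=\|h\|=0$, or type III.* Both elements have chain axes. This is clear in type III. In type II choose $y\approx gy$. By Lemma 4.2(c) we may take $y$ periodic, after conjugating $g$ by a power of $t$. Lemma 4.3 then gives a chain axis, since no positive power of $g$ fixes a point. The same applies to $h$.

A chain axis of an element of $\Gamma_n$ is its axis as an isometry. So $x_n$ carries the chain axis of $h$ in $T_n$ onto that of $g$. Apply Lemma 7.1. ∎

The group $G$ is finitely generated (§5), satisfies (D) (Proposition 6.1), and is conjugacy separable (Propositions 7.4 and 7.5). So it is tame. This completes the induction of §3 and proves Theorem B, and with it Theorem A and Corollary C. ∎
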